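\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\nm}[1]{\lVert #1\rVert}
\newcommand{\one}{\mathbf 1}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sw}{\mathsf w}
\newcommand{\lin}{\mathrm{lin}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The nonlinear threshold in the weakly collisional Boltzmann equation]{The nonlinear threshold for phase mixing and Taylor dispersion in the non-cutoff Boltzmann equation}
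\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study localized perturbations of a global Maxwellian for the non-cutoff Boltzmann equation on $\R^d$, $d\ge3$, as the collision frequency $\nu$ tends to zero. Bedrossian, Coti Zelati and Dolce proved enhanced dissipation, Taylor dispersion and Landau damping for perturbations below a small constant. We prove these estimates for perturbations of size up to $\eps_0A_\nu$, where $A_\nu\approx\nu^{-1}$ if $\gamma>1-d$ and $A_\nu\approx\nu^{-(d+\gamma+2s)/(1+2s)}$ if $\gamma<1-d$, with a logarithmic correction at $\gamma=1-d$. Here $\gamma$ and $s$ are the exponents of the kernel, and $\gamma+2s<2$. In particular, every smooth localized perturbation with nonnegative total density, however large, gives a global solution once $\nu$ is small. The scale $A_\nu$ is optimal for the linear regime: for data of size $A$, the relative error of the linearization is $O(A/A_\nu)$, and this bound is attained.
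\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We consider the Boltzmann equation with collision frequency $0<\nu\le1$,
\begin{equation}\label{eq:B}
\partial_tF+v\cdot\nabla_xF=\nu Q(F,F),\qquad x,v\in\R^d,\quad d\ge3,
\end{equation}
where
\[
Q(G,H)=\iint B\,(G'_*H'-G_*H)\dd\sigma\dd v_*,\qquad v',v'_*=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma .
\]
If $\theta$ is the angle between $v-v_*$ and $\sigma\in\mathbb S^{d-1}$, the kernel is $B=|v-v_*|^\gamma b(\cos\theta)$ with
\begin{equation}\label{eq:ker}
b(\cos\theta)\approx\theta^{1-d-2s}\one_{\theta\le\pi/2},\qquad 0<s<1,\qquad\gamma>-d,\qquad\gamma+2s<2 .
\end{equation}
This range contains all $\gamma\in(-d,0]$ and all inverse power laws in $d=3$. Let $\mu=(2\pi)^{-d/2}e^{-|v|^2/2}$ and $F=\mu+\sqrt\mu f$. Then
\begin{equation}\label{eq:f}
\partial_tf+v\cdot\nabla_xf+\nu\cL f=\nu\Gamma(f,f),
\end{equation}
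with $\Gamma(g,h)=\mu^{-1/2}Q(\sqrt\mu g,\sqrt\mu h)$ and $\cL f=-\Gamma(\sqrt\mu,f)-\Gamma(f,\sqrt\mu)$. We write $f^\lin$ for the solution with the same datum $f_{in}$ and with the right side of \eqref{eq:f} set to zero.

For $\nu=1$, small solutions of \eqref{eq:f} were constructed in \cite{GS1,AMUXY1}, and their optimal decay on $\R^d$ was found in \cite{St}. Bedrossian, Coti Zelati and Dolce \cite{BCD} described the limit $\nu\to0$, using ideas from the work \cite{CLN} on plasmas. They showed that the wavenumber $k$ decays at the rate
\[
\lambda(\nu,k)\approx\min\big\{\nu^{\frac1{1+2s}}|k|^{\frac{2s}{1+2s}},\ \nu^{-1}|k|^2\big\}.
\]
The first rate is \emph{enhanced dissipation} and the second is \emph{Taylor dispersion}. They also obtained Landau damping of the density. Their hypothesis is that $f_{in}$ is smaller than a constant $\eps_0$ independent of $\nu$, which lets the dissipation of $\cL$ absorb the nonlinearity.

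Dispersion gives a second way to control collisions. Near vacuum it was used by Luk \cite{Luk} for the Landau equation and by Chaturvedi \cite{Ch} for the non-cutoff Boltzmann equation. It also underlies the stability of traveling Maxwellians of finite mass \cite{BGGL,HL}. In $d=3$ the mechanism degenerates at $\gamma=-2$; see \cite{CL,Li} for the Landau equation beyond that value. Near a global Maxwellian, large amplitudes have been treated with angular cutoff, under smallness of integral norms \cite{DHWY}; see also \cite{CSZ,HJKLP} for recent related work. Without cutoff, the theories known to us require smallness in a weighted $L^\infty$ norm \cite{SS} or in a scaling-critical norm \cite{CNY}. (We have not determined which amplitudes the latter norm tolerates after rescaling.)

Our purpose is to find how large $f_{in}$ may be, in terms of $\nu$, before the linear description fails. Set $t_\nu=\nu^{-1/(1+2s)}$ and
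\begin{equation}\label{eq:Anu}
A_\nu=\Big(\nu\int_0^{t_\nu}\br t^{-d-\gamma}\dd t\Big)^{-1}\approx
\begin{cases}
\nu^{-1},&\gamma>1-d,\\
\nu^{-1}/\log(e/\nu),&\gamma=1-d,\\
\nu^{-\frac{d+\gamma+2s}{1+2s}},&\gamma<1-d .
\end{cases}
\end{equation}
In every case $A_\nu\to\infty$ as $\nu\to0$. The decay is described by two lengths:
\[
R_\nu(t)=\begin{cases}\max\{1,(\nu t^{1+2s})^{1/2s}\},&t\le1/\nu,\\ (t/\nu)^{1/2},&t\ge1/\nu,\end{cases}
\qquad
L_\nu(t)=\begin{cases}\max\{1,t\},&t\le1/\nu,\\ (t/\nu)^{1/2},&t\ge1/\nu.\end{cases}
\]
Let $q_0=0$ if $\gamma+2s\le0$, and otherwise fix any $q_0\in(0,1/8]$. We measure the data in
\[
\nm f_{X^n}=\sum_{|\alpha|\le n}\nm{\br v^ne^{q_0|v|^2}\partial^\alpha_{x,v}f}_{L^1_{x,v}} .
\]
A hat denotes the Fourier transform in $x$.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:ker}. For every $n\in\mathbb N$ there are $n_*\in\mathbb N$ and $\eps_0,C>0$, independent of $\nu\in(0,1]$, with the following property. If
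\[
\mu+\sqrt\mu f_{in}\ge0\qquad\text{and}\qquad A:=\nm{f_{in}}_{X^{n_*}}\le\eps_0A_\nu,
\]
then \eqref{eq:B} has a global nonnegative classical solution, and for all $t\ge0$ and almost every $k$:

\smallskip\noindent{\rm(i)} $\nm{\br v^n\hat f(t,k)}_{L^2_v}\le CA\br{R_\nu(t)k}^{-n}$.

\smallskip\noindent{\rm(ii)} If $|\partial^\beta\varphi(v)|\le\br v^n$ for $|\beta|\le n$, then $\rho=\int f\varphi\dd v$ satisfies $|\hat\rho(t,k)|\le CA\br{L_\nu(t)k}^{-n}$.

\smallskip\noindent{\rm(iii)} Both bounds hold for $f-f^\lin$, with $A$ replaced by $A^2/A_\nu$.
\end{theorem}

\begin{theorem}\label{thm:sharp}
Assume \eqref{eq:ker}. There are a nonnegative $f^0\in C_c^\infty(\R^{2d})$ and $c,\nu_0>0$ such that, for $\nu\le\nu_0$ and $0<A\le cA_\nu$, the solution with datum $Af^0$ satisfies
\[
\sup_{t\ge0}\nm{f(t)-f^\lin(t)}_{L^2_{x,v}}\ge cA^2/A_\nu .
\]
\end{theorem}

Thus data of size $o(A_\nu)$ follow the linearized flow for all time with relative error $o(1)$, and this is false for any scale of larger order than $A_\nu$.

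\begin{remark}
We have $\br{\lambda(\nu,k)t}\lesssim\br{R_\nu k}^2$ and $R_\nu\le L_\nu\approx\br t\br{\nu t}^{-1/2}$. Taking $n$ large and integrating in $k$ gives, for any prescribed $M,J,\beta$ and with $\lambda=\lambda(\nu,\nabla_x)$,
\begin{align*}
\nm{\br v^M\br{\lambda t}^Jf}_{L^2_{x,v}}&\lesssim AR_\nu^{-d/2},\\
\nm{\br v^M\br{\lambda t}^Jf}_{L^2_vL^\infty_x}&\lesssim A\big(\br{\nu t^{1+2s}}^{-d/2s}+\nu^{d/2}\br t^{-d/2}\big),\\
\nm{\br{L_\nu\nabla_x}^\beta\br{\lambda t}^J\rho}_{L^\infty_x}&\lesssim A\big(\br t^{-d}+\nu^{d/2}\br t^{-d/2}\big).
\end{align*}
These contain the three conclusions of \cite[Theorem 1.1]{BCD}. When $\gamma+2s\le0$, the norm of \cite{BCD} with enough derivatives and moments dominates $X^{n_*}$. So, for nonnegative $F$, the hypothesis $A\le\eps_0$ is relaxed to $A\le\eps_0A_\nu$ in the same class of data. We also drop the restriction $\gamma+2s>-d/2$ made there.
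\end{remark}

\begin{remark}
Theorem \ref{thm:sharp} shows that linearization fails at the scale $A_\nu$. It does not show blow-up, and we do not know whether solutions remain global above that scale. Formally, reaching $K/\nu$ for every $K$ would contain the large-data problem for a gas in vacuum. We do not treat the following cases of \cite{BCD}: $d=2$, the Landau operator, $\gamma+2s\ge2$, and $q_0=0$ when $\gamma+2s>0$.
\end{remark}

\section{Outline of the proof}\label{sec:outline}

For $1\le t\le t_\nu$, the perturbation seen at a point $x$ has density $At^{-d}$ and occupies a ball of radius $1/t$ in $v$. It therefore collides with itself at the rate $\nu At^{-d-\gamma}$. After $t_\nu$, collisions with the background smooth it out. This explains \eqref{eq:Anu}.

We work on $[0,1/\nu]$ with an energy method in which the nonlinearity is never absorbed by the dissipation. The top-order term is controlled by $F\ge0$, and the others by dispersion. At time $1/\nu$ the solution, rescaled to $\nu=1$, has size $\nu^dA\ll1$, and the theory of \cite{St} takes over. Until Section \ref{sec:late} we assume $t\le1/\nu$ and write $R=R_\nu(t)$.

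\subsection{Linearized problem}
We commute with
\[
Z=\nabla_v+t\nabla_x,\qquad Y=R\nabla_x,\qquad D=(Z,Y).
\]
The field $Z$ commutes with transport, while $[\partial_t+v\cdot\nabla_x,Y]=(\dot R/R)Y$ and $\dot R/R\lesssim t^{-1}\one_{t>t_\nu}$. Put $\varrho=\max\{\gamma+2s,0\}<2$. Fix $\gamma_0$, $p>2$ and $m$ such that
\begin{equation}\label{eq:par}
1-d<\gamma_0<\min\{-\tfrac d2,-2s\},\qquad\gamma_*:=\min\{\gamma,\gamma_0\},\qquad\tfrac d2+\gamma_*+2s<\tfrac dp<m<2s .
\end{equation}
This is possible because $d\ge3$. With $\kappa=s/(2d(1+2s))$, define
\begin{gather*}
R_1=R^{1+\kappa},\qquad\ell=\min\{1,R/t\},\qquad\ell_1=\min\{1,R_1/t\},\\
\fa=\br t^{-d/2}\ell^{d/2+\gamma_*}R^{d\kappa},\qquad\Theta=\nu\ell_1^{-2s}+\nu A_\nu\fa .
\end{gather*}
Since $\ell\nabla_v=\ell Z-(\ell t/R)Y$, the operator $\ell\nabla_v$ is a bounded combination of the fields $D$.

For $t\le t_\nu$ we have $\ell=\ell_1\approx\br t^{-1}$ and $\fa\approx\br t^{-d-\gamma_*}$. For $t\ge t_\nu$ we have $\ell^{2s}=\nu t\ge t_\nu^{-2s}$ and $R^{d\kappa}=(t/t_\nu)^{1/4}$. Hence $\fa\lesssim t_\nu^{-d-\gamma_*}(t/t_\nu)^{-5/4}$ there, and also $\nu\ell_1^{-2s}=\max\{\nu,t^{-1}R^{-2s\kappa}\}$. It follows that
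\begin{equation}\label{eq:Theta}
\int_0^{1/\nu}\Theta\dd t\lesssim1,\qquad\text{and for $t\ge t_\nu$:}\qquad\ell^{2s}\fa\lesssim A_\nu^{-1},\quad t^{-1}(R/R_1)^2\le\Theta .
\end{equation}

If $\varrho=0$, set $q(t)=\frac14$. If $\varrho>0$, set $q(t)=\frac14+q_0-\delta\int_0^t\Theta$, where $\delta\in(0,1]$ is independent of $\nu$ and so small that $q\ge\frac14$. Decreasing Gaussian weights go back to the local theory \cite{AMUXY2}. Let
\[
g=e^{q|v|^2}(F-\mu),\qquad\mu_q=e^{q|v|^2}\mu,\qquad\cT_P(g,h)=\iint BP_*(g'_*h'-g_*h)\dd\sigma\dd v_*,
\]
and write $\cT=\cT_P$ when $P=e^{-q|v|^2}$. Since $f=(2\pi)^{d/4}e^{-(q-1/4)|v|^2}g$, bounds on $g$ pass to $f$. Equation \eqref{eq:B} is the case $H=\bar g=g$, $S=0$ of
\begin{equation}\label{eq:H}
(\partial_t+v\cdot\nabla_x-\dot q|v|^2)H=\nu\cT(\mu_q+\bar g,H)+\nu\cT(H,\mu_q)+S .
\end{equation}
The fields $D_i$ obey the Leibniz rule
\begin{equation}\label{eq:Leib}
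D_i\cT_P(g,h)=\cT_P(D_ig,h)+\cT_P(g,D_ih)+\cT_{D_iP}(g,h).
\end{equation}

As in \cite{Luk,Ch}, we use a weight in $x-tv$. Ours spreads in time and will be adapted to the datum. Given $c_j\ge0$ with $\sum_{j\in\mathbb Z^d}c_j=1$, define $\sw\ge1$ by
\[
\sw^{-p}=\sum_jc_j\br{(x-tv-j)/R_1}^{-mp}.
\]
Peetre's inequality, termwise differentiation and $mp>d$ give, uniformly in $(c_j)$,
\begin{equation}\label{eq:w}
\begin{gathered}
(\partial_t+v\cdot\nabla_x)\sw\le0,\qquad Z\sw=0,\qquad|\nabla_v^i\nabla_x^l\sw|\lesssim\ell_1^{-i}R_1^{-l}\sw,\\
\sw(t,x,v_1)\lesssim\sw(t,x,v_2)\br{(v_1-v_2)/\ell_1}^m,\qquad\nm{\br v^{-d}\sw^{-1}}_{L^p_v}\lesssim\ell_1^{d/p}.
\end{gathered}
\end{equation}
Fix $n_0=2d+4$ and $M_1=2d+2+d/s$. For $N\ge4d+10$, $M\ge NM_1+n_0$ and $\omega\in\{1,\sw\}$, let
\[
W_j=\br v^{M-jM_1}\omega,\qquad E[H]=\sum_{|\alpha|\le N}\eta^{|\alpha|}\nm{W_{|\alpha|}D^\alpha H}^2,\qquad\nm g_{(j)}=\sum_{|\alpha|\le j}\nm{\sw\br v^{n_0}D^\alpha g}.
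\]

\begin{proposition}\label{prop:lin}
There are $\eta,\eps_1>0$, independent of $\nu$ and $(c_j)$, such that the following holds. Let $H$ solve \eqref{eq:H} on $[0,T]\subset[0,1/\nu]$, with the regularity of Lemma \ref{lem:local}. Assume that $\mu_q+\bar g\ge0$ and $\nm{\bar g}_{(N)}\le\eps_1A_\nu$. Then
\[
E[H]^{1/2}(t)\lesssim E[H]^{1/2}(0)+\int_0^tE[S]^{1/2}\dd t' .
\]
\end{proposition}

\subsection{Nonlinear problem}
Proposition \ref{prop:lin} closes the $L^2$ estimate directly. To obtain bounds that are pointwise in $k$, we estimate the nonlinearity in $L^1$ and treat it as a source. Let
\[
\nm H_{\cF^n}=\sum_{|\alpha|\le n}\nm{\br v^n\widehat{D^\alpha H}}_{L^\infty_kL^2_v},\qquad\nm H_{\cW^n}=\sum_{|\alpha|\le n}\nm{\br v^nD^\alpha H}_{L^1_{x,v}},
\]
and let $g^\lin$ solve \eqref{eq:H} with $\bar g=S=0$ and datum $g(0)$.

\begin{proposition}\label{prop:nl}
Given $n$, let $N$, $M$, $n_*$ be large and $\eps_0$ small, chosen in this order. Under the hypotheses of Theorem \ref{thm:main}, the solution exists on $[0,1/\nu]$. There, with $\omega=\sw$ and suitable $(c_j)$,
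\[
E[g]\lesssim A^2,\qquad\nm{g^\lin}_{\cF^n}\lesssim A,\qquad\nm{g-g^\lin}_{\cF^n}\lesssim A^2/A_\nu .
\]
\end{proposition}

\subsection{Notation}
We write $\br v=(1+|v|^2)^{1/2}$. Unmarked norms and inner products are those of $L^2_{x,v}$, or of $L^2_v$ when $x$ is fixed. The space $H^s$ always refers to $v$. Implicit constants do not depend on $\nu$, $t$ or $(c_j)$, except in the appendix. The letter $P$ stands for a derivative of $e^{-q|v|^2}$, and $\bar\mu$ for a derivative of $\mu_q$, possibly of order zero. Here $q\in[\frac14,\frac38]$.

\section{Preliminaries}\label{sec:prelim}

\subsection{The collision operator with weights}
In this subsection and the next, $\ell\in(0,1]$ is arbitrary. A weight $W=\br v^M\omega(v)$, $M\in\R$, is \emph{admissible at scale $\ell$} if
\[
|\nabla^i\omega|\lesssim\ell^{-i}\omega\quad(i\le2),\qquad\omega(v_1)\lesssim\omega(v_2)\br{(v_1-v_2)/\ell}^m .
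\]
It is then admissible at all smaller scales. Define
\begin{gather*}
\cK_gh=W\cT_P(g,h/W),\qquad|h|_j=\sum_{i\le j}\ell^i|\nabla^i_vh|,\qquad\Lambda(r)=r^\gamma\big(1+(r/\ell)^{2s}\big),\\
\Lambda_g(v)=\int|g_*|\Lambda(|v-v_*|)\dd v_*,\qquad\cN_j(h)=\nm{\Lambda_g^{1/2}|h|_j}_{L^2_v}.
\end{gather*}
The superscripts $<$ and $>$ mean that $\Lambda$ is replaced by $\Lambda\one_{r\le\ell}$ and $\Lambda\one_{r>\ell/2}$, respectively.

\begin{lemma}\label{lem:K}
If $W$ is admissible at scale $\ell$, then $\cK=\cK_g$ satisfies:
\begin{enumerate}
\item[(a)] $|\br{\cK h,u}|\lesssim\cN_i(h)\cN_{2-i}(u)$ for $i=0,1,2$;
\item[(b)] $|\br{\cK h,u}-\br{\cK u,h}|\lesssim\cN_1(h)\cN_0(u)$;
\item[(c)] $|\cK h|\lesssim\Lambda_g\nm{|h|_2}_{L^\infty}$ and $\nm{\cK h}_{L^1}\lesssim\int\Lambda_g|h|_2\dd v$;
\item[(d)] $|\br{\cK h,u}|\lesssim\nm{\Lambda^<_g}\,\nm{|h|_2}_{L^\infty}\nm u+\cN_2^>(h)\cN_0^>(u)$;
\item[(e)] if $g\ge0$ and $P=e^{-q|v|^2}$, then $\br{\cK h,\operatorname{sgn}h}\lesssim\int\Lambda_g|h|\dd v$ and
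\[
\br{\cK h,h}\le-c\iiint_{|v_*|\le1,\ |v'-v|\le\ell}Bg_*(h'-h)^2\dd\sigma\dd v_*\dd v+C\cN_0(h)^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We use the regular change of variables of \cite{ADVW} in polar coordinates around $v_*$; compare the radial and spherical decomposition in \cite{He}. The identities below are derived for $\theta$ bounded away from zero. They pass to the limit when the azimuthal integral is taken first.

Fix $v_*$ and write $v=v_*+re$ with $|e|=1$. Then $v'=v^+:=v_*+r\cos\vartheta\,e'$, where $\vartheta=\theta/2\le\pi/4$ is the angle between $e$ and a unit vector $e'$. Moreover $b\dd\sigma=\tilde b(\vartheta)\dd e'$ with $\tilde b\approx\vartheta^{1-d-2s}$. Put $v^-=v_*+re'/\cos\vartheta$ and $z^\pm=v^\pm-v$, and write $h^\pm=h(v^\pm)$. The weak form $\br{\cT_P(g,h),u}=\iiint Bg_*h(P'_*u'-P_*u)$ gives $\cK=\int g_*T\dd v_*$, where
\begin{align*}
T^*u&=r^\gamma\int\tilde b\,(\psi^+u^+-P_*u)\dd e',&\psi^+&=P(v_*-z^+)\frac{W(v^+)}{W(v)},\\
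Th&=r^\gamma\int\tilde b\,(\psi^-h^--P_*h)\dd e',&\psi^-&=\frac{P(v_*+z^-)}{(\cos\vartheta)^{d+\gamma}}\frac{W(v)}{W(v^-)} .
\end{align*}
The second line follows from the first by exchanging $e$ and $e'$ and substituting $r/\cos\vartheta$ for $r$.

In a collision with $\theta\le\pi/2$ we have $|v'-v|\le|v'_*-v|$, so $|v'|\le2|v|+|v'_*|$. Conservation of energy gives $|v|\le|v'|+|v'_*|$. Hence the factor $P(v'_*)$ absorbs any power of $\br{v'}/\br v$. Both $(v,v^+)$ and $(v^-,v)$ are collision pairs, and therefore
\begin{equation}\label{eq:psi1}
|\psi^\pm|\lesssim\br{r\vartheta/\ell}^m .
\end{equation}
Let $\Xi=\vartheta^2+(r\vartheta/\ell)^2$ if $r\vartheta\le\ell$, and $\Xi=(r\vartheta/\ell)^m$ otherwise. Since $m<2s$,
\[
r^\gamma\int\tilde b\,\Xi\dd e'\lesssim\Lambda(r).
\]
When $r\vartheta\le\ell$, Taylor's formula gives
\begin{equation}\label{eq:psi2}
\psi^\pm=P_*+z^\pm\cdot\mathbf a^\pm(v,v_*)+O(\Xi),\qquad|\mathbf a^\pm|\lesssim\ell^{-1}.
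\end{equation}
Here $|z^\pm|\lesssim r\vartheta$. The azimuthal means of $z^+$ and $z^-$ are $-r\sin^2\vartheta\,e$ and $0$. Finally, $|v^+-v^-|\lesssim r\vartheta^2\le\ell\,\Xi$.

Let $[h]_j$ be the sum of the values of $|h|_j$ at the vertices of the triangle $v,v^+,v^-$ and of its averages over the three sides. We claim that
\begin{equation}\label{eq:pt}
|Th|+|T^*h|\lesssim r^\gamma\int\tilde b\,\Xi\,[h]_2\dd e',\qquad|Th-T^*h|\lesssim r^\gamma\int\tilde b\,\Xi\,[h]_1\dd e' .
\end{equation}
In the region $r\vartheta>\ell$ both bounds follow from \eqref{eq:psi1}. In the region $r\vartheta\le\ell$,
\[
\psi^\pm h^\pm-P_*h=z^\pm\cdot(P_*\nabla h+\mathbf a^\pm h)+O(\Xi[h]_2),
\]
and the first term has azimuthal mean $O(\Xi|h|_1)$. For the second bound, write
\[
\psi^-h^--\psi^+h^+=P_*(h^--h^+)+(\psi^--P_*)(h^--h)-(\psi^+-P_*)(h^+-h)+(\psi^--\psi^+)h .
\]
The first three terms are $O(\Xi[h]_1)$. By \eqref{eq:psi2}, the last has azimuthal mean $O(\Xi|h|)$. This proves \eqref{eq:pt}.

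For fixed $\vartheta$, a point in a given position on the triangle has the form $v_*+\lambda re''$, where $\lambda\in[2^{-1/2},2^{1/2}]$ is a constant. By rotation invariance, $e''$ is uniformly distributed on the sphere when the pair $(e,e')$ is uniformly distributed among pairs at angle $\vartheta$. Rescaling $r$ therefore gives
\begin{equation}\label{eq:cv}
\iint r^\gamma\tilde b\,\Xi\,[h]_j^a\dd e'\dd v\lesssim\int\Lambda(r)|h|_j^a\dd v,\qquad a=1,2 .
\end{equation}
Now \eqref{eq:pt}, \eqref{eq:cv} and the Cauchy--Schwarz inequality yield (b), (c), and (a) for $i=0,2$. For (d), use the pointwise bound on $Th$ where $r\le\ell$, and Cauchy--Schwarz where $r>\ell$.

Expanding the product gives the identity
\[
\br{Th,u}+\br{Tu,h}=-\iint r^\gamma\tilde b\,\psi^+(h^+-h)(u^+-u)\dd e'\dd v+\br{(T1+T^*1)h,u}.
\]
By \eqref{eq:pt}, $|T1|+|T^*1|\lesssim\Lambda(r)$. Also $|\psi^+(h^+-h)(u^+-u)|\lesssim\Xi[h]_1[u]_1$. Together with (b), this proves (a) for $i=1$. If $P=e^{-q|v|^2}$, then $\psi^\pm\ge0$, and $\psi^+\gtrsim1$ when $|v_*|\le1$ and $|z^+|\le\ell$. The identity then gives the second bound in (e). The first follows from $\operatorname{sgn}(h)Th\le T|h|$ and $\int T|h|=\int|h|T^*1$.
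\end{proof}

\subsection{Linearized operator}
We use the following case of the coercivity theorem of Gressman and Strain \cite[Theorem 1 and Corollary L]{GS2}, combined with the comparison of their norm with $H^s$ given there. Let $B_1$ be the unit ball. If $0\le G\le\one_{B_1}$ and $\int G\ge c_0>0$, then
\begin{equation}\label{eq:GS}
\nm{\br v^{\gamma/2}h}_{H^s}^2\lesssim_{c_0}\iiint BG_*(h'-h)^2\dd\sigma\dd v_*\dd v+\nm{\br v^{\gamma/2+s}h}^2 .
\end{equation}

\begin{lemma}\label{lem:mu}
Let $W=\br v^M\omega$ be admissible at scale $\ell$, and put $\nm u_{s,\ell}=\nm u_{H^s}+\ell^{-s}\nm u$. Then:
\begin{enumerate}
\item[(a)] $\Lambda_{\bar\mu}\lesssim\ell^{-2s}\br v^\varrho$;
\item[(b)] $|\br{\cK_{\bar\mu}h,u}|\lesssim\nm{\br v^{d+\varrho}h}_{s,\ell}\nm{\br v^{-d}u}_{s,\ell}$;
\item[(c)] $\nm{W\cT_P(H,\bar\mu)}\lesssim\ell^{-2s}\nm{\omega\br v^{n_0}H}$ and $\nm{\br v^M\cT_P(H,\bar\mu)}_{L^1}\lesssim\nm{\br v^2H}_{L^1}$;
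\item[(d)] if $P=e^{-q|v|^2}$, $G\ge0$ and $\nm{G-\mu_q}_{L^1}\le\frac12\int_{B_1}\mu$, then
\[
\br{\cK_Gh,h}\le-c\nm{\br v^{-d}h}_{H^s}^2+C\int(\Lambda_G+\ell^{-2s}\br v^\varrho)h^2\dd v .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is immediate from $\gamma>-d$.

For (b), consider the form $\mathcal B(h,u)=\br{\cK_{\bar\mu}(\br v^{-d-\varrho}h),\br v^du}$. Apply Lemma \ref{lem:K}(a) with the weight $\br v^{d+\varrho/2}W$, at any scale $\ell'\le\ell$. With $|\cdot|_2$ taken at that scale,
\[
|\mathcal B(h,u)|\lesssim\ell'^{-2s}\min\{\nm{|h|_2}\nm u,\ \nm h\nm{|u|_2}\}.
\]
Decompose $h$ and $u$ into dyadic frequency blocks $h_i,u_j$, $i,j\ge0$, of frequencies $2^i/\ell$ and $2^j/\ell$. The lowest block contains all frequencies $\lesssim1/\ell$. Choosing $\ell'=2^{-\min\{i,j\}}\ell$ gives
\[
|\mathcal B(h_i,u_j)|\lesssim2^{-s|i-j|}\,(2^i/\ell)^s\nm{h_i}\,(2^j/\ell)^s\nm{u_j},
\]
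and Schur's test proves (b).

For (c), apply Lemma \ref{lem:K}(c) at scale $1$ with a large polynomial weight. For every $a$,
\[
|\cT_P(H,\bar\mu)|\lesssim_a\br v^{-a}\int|H_*|r^\gamma\br r^{2s}\dd v_*,\qquad r=|v-v_*| .
\]
This gives the $L^1$ bound. For the $L^2$ bound, use $\omega(v)\lesssim\ell^{-2s}\omega(v_*)\br r^m$, the estimate $r^\gamma\br r^{2s+m}\lesssim r^\gamma\one_{r\le1}+\br v^4\br{v_*}^4$, and Young's inequality.

For (d), the function $\tilde G=\min\{G,\mu\}\one_{B_1}$ has mass at least $\frac12\int_{B_1}\mu$. In the negative term of Lemma \ref{lem:K}(e), replace $G$ by $\tilde G$. By \eqref{eq:cv}, the restriction $|v'-v|\le\ell$ can then be removed at the cost $C\int\Lambda_\mu h^2$. Now apply \eqref{eq:GS}.
\end{proof}

\subsection{Nonlinear operator}
From now on $\ell=\ell(t)$ as in Section \ref{sec:outline}, and $\Lambda_g$ is taken at this scale unless we say otherwise. Fix a finite $p_1\ge2/\kappa$ with $d/p_1<d/p-(d/2+\gamma_*+2s)$.

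\begin{lemma}\label{lem:disp}
For functions of $(x,v)$, and $W=\br v^M\omega$ with $\omega\in\{1,\sw\}$,
\begin{align}
\nm{\br v^{-\varrho}\Lambda_g}_{L^\infty_{x,v}}+\nm{\br v^{-\varrho-1}\Lambda_g}_{L^{p_1}_{x,v}}&\lesssim\fa\nm g_{(2d)},\label{eq:low}\\
\nm g_{L^\infty_xL^1_v}&\lesssim\ell^{2s}\fa\nm g_{(d)},\label{eq:mass}\\
|\br{\cK_gh,u}|&\lesssim\fa\nm g_{(0)}\nm{\br v^{\varrho/2}u}\sum_{|\alpha|\le2d+2}\nm{\br v^{\varrho/2}D^\alpha h}.\label{eq:high}
\end{align}
\end{lemma}

\begin{proof}
We start from a Klainerman--Sobolev inequality, as in \cite{Smu}. We have
\[
t^d\partial_{x_1}\cdots\partial_{x_d}\int u^2\dd v=\int Z_1\cdots Z_d(u^2)\dd v,
\]
and $Y=\nabla_x$ for $t\le1$. Integrating in $x$ and interpolating with $L^2$ gives
\begin{equation}\label{eq:KS}
\nm u_{L^a_xL^2_v}\lesssim\br t^{-d/2+d/a}\sum_{|\alpha|\le d}\nm{D^\alpha u},\qquad2\le a\le\infty .
\end{equation}
Fix $x$ and let $a\in\{p_1,\infty\}$. Young's inequality and Sobolev's inequality at scale $\ell$ give
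\begin{equation}\label{eq:near}
\nm{\Lambda_g^<}_{L^2_v}\lesssim\ell^{d+\gamma_*}\nm g_{L^2_v},\qquad\nm{\Lambda^<_g}_{L^a_v}\lesssim\ell^{d/2+\gamma_*+d/a}\nm{|g|_d}_{L^2_v}.
\end{equation}
For $r>\ell/2$ we have $\Lambda\lesssim\ell^{-2s}(r^{\gamma_*+2s}+\br v^\varrho\br{v_*}^\varrho)$. Let $1/p_2=1/2+1/p$. By \eqref{eq:w} and $\ell_1\le\ell R^\kappa$,
\begin{equation}\label{eq:Lp}
\nm g_{L^{p_2}_v}+\nm{\br v^\varrho g}_{L^1_v}\lesssim\ell^{d/p}R^{d\kappa/2}\nm{\sw\br v^{n_0}g}_{L^2_v}.
\end{equation}
Let $1/p_3=1/2-1/p+1/a$. The choice of $p_1$ gives $\gamma_*+2s+d/p_3<0$, so $r^{\gamma_*+2s}\one_{r>\ell/2}$ has $L^{p_3}$ norm $O(\ell^{\gamma_*+2s+d/p_3})$. Young's inequality then yields
\begin{equation}\label{eq:far}
\nm{\br v^{-\varrho'}\Lambda^>_g}_{L^a_v}\lesssim\ell^{d/2+\gamma_*+d/a}R^{d\kappa/2}\nm{\sw\br v^{n_0}g}_{L^2_v},
\end{equation}
where $\varrho'=\varrho$ if $a=\infty$, and $\varrho'=\varrho+1$ if $a=p_1>d$.

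Now \eqref{eq:low} follows from \eqref{eq:KS}, \eqref{eq:near} and \eqref{eq:far}, because $(\ell\br t)^{d/p_1}\lesssim R^{d\kappa/2}$. The bound \eqref{eq:mass} follows from \eqref{eq:Lp}, \eqref{eq:par} and \eqref{eq:KS}. For \eqref{eq:high}, insert \eqref{eq:near}, \eqref{eq:far} and $\nm{|h|_2}_{L^\infty_v}\lesssim\ell^{-d/2}\nm{|h|_{d+2}}_{L^2_v}$ into Lemma \ref{lem:K}(d), and apply \eqref{eq:KS} to the factor containing $h$.
\end{proof}

\section{Linear estimates}\label{sec:lin}

\subsection{Enhanced dissipation}
The next inequality pays for the growth of $R$. It takes the place of the hypocoercive cross term of \cite{BCD}.

\begin{lemma}\label{lem:mix}
For $t_\nu\le t\le1/\nu$ and every $\delta'>0$,
\[
\frac1t\nm{Yu}^2\le\delta'\nu\nm{\br v^{-d}Yu}_{L^2_xH^s}^2+C_{\delta'}\nu\nm{\br v^{d/s-d}u}_{L^2_xH^s}^2+C\nu\nm{Zu}^2 .
\]
\end{lemma}

\begin{proof}
Let $\xi$ be dual to $v$. One of $|\xi|$ and $|\xi+tk|$ is at least $t|k|/2$, so
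\[
1\lesssim(|\xi|/t|k|)^{2s}+(|\xi+tk|/t|k|)^2 .
\]
Multiply by $R^2|k|^2/t$, and use $R^{2s}=\nu t^{1+2s}$ and $R^2/t^3\le\nu$. For each $k$ we get
\[
t^{-1}(R|k|)^2\nm{\hat u}^2\lesssim\nu(R|k|)^{2-2s}\nm{\hat u}_{H^s}^2+\nu\nm{\widehat{Zu}}^2 .
\]
Conclude with $\nm{\hat u}_{H^s}\lesssim\nm{\br v^{-d}\hat u}_{H^s}^{1-s}\nm{\br v^{d/s-d}\hat u}_{H^s}^s$ and Young's inequality.
\end{proof}

\subsection{Proof of Proposition \ref{prop:lin}}
For $|\alpha|=j\le N$ put $h_\alpha=W_jD^\alpha H$, and define
\[
E_j=\sum_{|\alpha|=j}\nm{h_\alpha}^2,\qquad\cD_j=\one_{t>t_\nu}\sum_{|\alpha|=j}\nm{\br v^{-d}h_\alpha}^2_{L^2_xH^s},\qquad E_j^+=\sum_{|\alpha|\le j}\nm{\br v^{\varrho/2}h_\alpha}^2 .
\]
Apply $W_jD^\alpha$ to \eqref{eq:H} and pair with $h=h_\alpha$. By \eqref{eq:w}, the transport derivative of the weight has a favorable sign. The term containing $\dot q$ gives $-|\dot q|\nm{|v|h}^2+O(\Theta E_j^+)$, since lower derivatives carry higher weights. Apart from the source, four kinds of terms remain. We use freely that $|D^\beta W_j|\lesssim W_j$ and that $\ell\nabla_v$ is a bounded combination of the fields $D$.

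\medskip\noindent$\diamond$ \textbf{Principal term.} This is $\nu\br{\cK_Gh,h}$ with $G=\mu_q+\bar g\ge0$. We work at the scale $\ell_1$. Since $\Lambda$ decreases when the scale increases, Lemma \ref{lem:mu}(a) and \eqref{eq:low} give $\nu\Lambda_G\lesssim\Theta\br v^\varrho$. For $t\le t_\nu$ we apply Lemma \ref{lem:K}(e). For $t>t_\nu$, \eqref{eq:mass} and \eqref{eq:Theta} give $\nm{\bar g}_{L^\infty_xL^1_v}\lesssim\eps_1$, so Lemma \ref{lem:mu}(d) applies if $\eps_1$ is small. Summing over $|\alpha|=j$, the contribution is at most
\[
-c\nu\cD_j+C\Theta E_j^+ .
\]

\medskip\noindent$\diamond$ \textbf{Commutators.} By \eqref{eq:Leib}, these have the form $\nu\br{\cK_{g_1}u,h}$, where $u=W_jD^{\alpha_2}H$, $|\alpha_2|<j$ and $|\alpha_1|+|\alpha_2|\le j$. Here $g_1$ is $D^{\alpha_1}\bar g$ or $D^{\alpha_1}\mu_q$, and $P$ may be differentiated. Suppose first that $g_1=D^{\alpha_1}\bar g$. We work at the scale $\ell$ and distinguish three cases.

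If $|\alpha_1|>N/2$, then $|\alpha_2|+2d+2<j$, and we use \eqref{eq:high}.

If $|\alpha_1|\le N/2$ and $|\alpha_2|\le j-2$, we use Lemma \ref{lem:K}(a) with $i=2$, and \eqref{eq:low}.

If $|\alpha_2|=j-1$, then $|\alpha_1|\le1$ and $h=W_jD_iD^{\alpha_2}H$ for some $i$. To avoid losing a derivative we symmetrize, as in \cite{Luk,Ch}. The integral of $D_i[\cT_P(g_1,u/W_j)W_ju]$ over $\R^{2d}$ vanishes, so
\[
\br{\cK_{g_1}u,h}+\br{\cK_{g_1}h,u}=-\br{\cK'u,u}-2\br{\cK_{g_1}u,(D_i\log W_j)u},
\]
where $\cK'$ is the sum of the two operators in which $D_i$ falls on $g_1$ or on $P$. The function $D_i\log W_j$ is bounded, as is its image under $\ell\nabla_v$. Thus the right side is controlled by Lemma \ref{lem:K}(a) with $i=1$. The difference $\br{\cK_{g_1}u,h}-\br{\cK_{g_1}h,u}$ is controlled by Lemma \ref{lem:K}(b). Both bounds involve at most $j$ derivatives of $H$, and we apply \eqref{eq:low} to the coefficient.

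In all three cases,
\[
\nu|\br{\cK_{g_1}u,h}|\lesssim\nu\fa\nm{\bar g}_{(N)}E_j^+\lesssim\Theta E_j^+ .
\]

Now suppose that $g_1=D^{\alpha_1}\mu_q$. For $t\le t_\nu$ we have $\ell=\ell_1$. The last two arguments, with Lemma \ref{lem:mu}(a) in place of \eqref{eq:low}, then give $C\Theta E_j^+$ for every $\alpha_1$. For $t>t_\nu$ we use Lemma \ref{lem:mu}(b) at the scale $\ell_1$. Since $M_1\ge2d+\varrho$, the sum of these terms is at most
\[
\frac c4\nu\cD_j+C\nu\sum_{i<j}\cD_i+C\Theta E_j^+ .
\]

\medskip\noindent$\diamond$ \textbf{The term $\cT(H,\mu_q)$.} By \eqref{eq:Leib} and Lemma \ref{lem:mu}(c) at the scale $\ell_1$, it contributes at most $C\Theta E_j^+$.

\medskip\noindent$\diamond$ \textbf{Growth of $R$.} This term is present only for $t>t_\nu$ and $j\ge1$. It is bounded by a sum of terms $Ct^{-1}\nm{W_jYD^{\alpha'}H}^2$ with $|\alpha'|=j-1$. Put $u=W_jD^{\alpha'}H$ and $\mathbf y=Y\log\omega$, so that
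\[
W_jYD^{\alpha'}H=Yu-\mathbf yu,\qquad|\mathbf y|+\ell_1|\nabla_v\mathbf y|\lesssim R/R_1 .
\]
By \eqref{eq:Theta}, $t^{-1}\nm{\mathbf yu}^2\lesssim\Theta E_j^+$. To $t^{-1}\nm{Yu}^2$ we apply Lemma \ref{lem:mix}. We have $\nu\nm{Zu}^2\lesssim\Theta E_j^+$, and $\nm{\br v^{d/s-d}u}^2_{L^2_xH^s}\lesssim\cD_{j-1}$ because $M_1\ge d/s$. Multiplication by $\mathbf y$ is bounded for the norm $\nm\cdot_{s,\ell_1}$, so
\[
\nm{\br v^{-d}Yu}^2_{L^2_xH^s}\lesssim\cD_j+\cD_{j-1}+\ell_1^{-2s}E_j^+ .
\]
For small $\delta'$, the total is at most $\frac c4\nu\cD_j+C\nu\cD_{j-1}+C\Theta E_j^+$.

\medskip
Collecting the four bounds, we obtain
\[
\frac12\frac{\rm d}{{\rm d}t}E_j+\frac c2\nu\cD_j+|\dot q|\sum_{|\alpha|=j}\nm{|v|h_\alpha}^2\le C\nu\sum_{i<j}\cD_i+C\Theta E_j^++\sum_{|\alpha|=j}\br{W_jD^\alpha S,h_\alpha}.
\]
Multiply by $\eta^j$ and sum over $j$. For small $\eta$, the terms $\cD_i$ on the right are absorbed. If $\varrho>0$, then $|\dot q|=\delta\Theta$ and $C\br v^\varrho\le\delta|v|^2+C'$, because $\varrho<2$. Hence, in all cases,
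\[
\frac{\rm d}{{\rm d}t}E[H]\lesssim\Theta E[H]+E[H]^{1/2}E[S]^{1/2}.
\]
Gr\"onwall's inequality and \eqref{eq:Theta} finish the proof.\qed

\subsection{Pointwise bounds in frequency}

\begin{corollary}\label{cor:F}
For every $n$ there is $n'$ such that regular solutions of \eqref{eq:H} with $\bar g=0$ satisfy
\[
\nm{H(t)}_{\cF^n}\lesssim\nm{H(0)}_{\cW^{n'}}+\int_0^t\nm S_{\cW^{n'}}\dd t' .
\]
\end{corollary}

\begin{proof}
The equation commutes with Fourier multipliers in $x$. Apply Proposition \ref{prop:lin} with $\omega=1$ to the part of $H$ with frequencies in two small balls around $\pm k$. Divide by the square root of their volume and let them shrink. This proves the bound with norms $\cF^{n'}$ on the right, for some $n'$. On the Fourier side $Z=e^{-itk\cdot v}\nabla_ve^{itk\cdot v}$, so the embedding $W^{d,1}(\R^d)\subset L^2$ gives $\nm S_{\cF^{n'}}\lesssim\nm S_{\cW^{n'+d}}$. The datum is treated in the same way.
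\end{proof}

\section{Nonlinear estimates}\label{sec:nl}

\subsection{Proof of Proposition \ref{prop:nl}}
Let $n'\ge n$ be given by Corollary \ref{cor:F}. Take $N>p_1(n'+2)$ and $M\ge NM_1+n_0+n'+5$, with $N$ also large enough for the regularity needed in that corollary. We may assume $f_{in}\ne0$.

\medskip\noindent$\diamond$ \textbf{The $L^2$ bound.} With $M^\sharp$ as in Lemma \ref{lem:local}, let
\[
a_j=\sum_{|\alpha|\le N+2}\nm{\br v^{M^\sharp}\partial^\alpha g(0)}_{L^2((j+[0,1)^d)\times\R^d)},\qquad c_j=a_j\Big/\sum_ia_i .
\]
Sobolev's inequality on each cube gives $\sum a_j\lesssim A$ if $n_*$ is large. At $t=0$ we have $\sw^2\lesssim c_j^{-2/p}\le c_j^{-1}$ on the $j$th cube. Hence both $E[g](0)$ and the higher energy $E^\sharp[g](0)$ of Lemma \ref{lem:local} are bounded by
\[
C\sum_{a_j\ne0}a_j^2/c_j\lesssim A^2 .
\]
As long as $\nm g_{(N)}\le\eps_1A_\nu$, Proposition \ref{prop:lin} with $H=\bar g=g$ gives
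\[
\nm g_{(N)}\lesssim E[g]^{1/2}\lesssim A\le\eps_0A_\nu .
\]
For small $\eps_0$ this improves the assumption. By continuity and Lemma \ref{lem:local}, the solution exists on $[0,1/\nu]$ and $E[g]\lesssim A^2$.

\medskip\noindent$\diamond$ \textbf{The $L^1$ bound.} Let $U=\br v^{n'+3}g$. Multiply the equation by $\br v^{n'+3}\operatorname{sgn}g$. Use Lemma \ref{lem:K}(e) at scale $1$, Lemma \ref{lem:mu}(a),(c) and \eqref{eq:low}. This gives
\[
\frac{\rm d}{{\rm d}t}\nm U_{L^1}+|\dot q|\,\nm{|v|^2U}_{L^1}\le C\Theta\nm{\br v^\varrho U}_{L^1}.
\]
The integration in $x$ is justified by a cutoff, since $\br v^2U\in L^1$ by Lemma \ref{lem:local}. Absorbing $\br v^\varrho$ as before, we get $\nm U_{L^1}\lesssim A$.

Let $\zeta=2/p_1$, so that the exponent conjugate to $p_1$ satisfies $1/p_1'=(1-\zeta)+\zeta/2$. For $|\alpha|<\zeta N$,
\[
\nm{D^\alpha U}_{L^{p_1'}}\lesssim\nm U_{L^1}^{1-\zeta}\Big(\sum_{|\beta|\le N}\nm{D^\beta U}\Big)^\zeta\lesssim A .
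\]
This is the Gagliardo--Nirenberg inequality in the coordinates $((x-tv)/R,v)$, in which the fields $D$ are the partial derivatives. The powers of the Jacobian on the two sides cancel. Now \eqref{eq:Leib}, Lemma \ref{lem:K}(c), H\"older's inequality and \eqref{eq:low} give
\[
\nm{\cT(g,g)}_{\cW^{n'}}\lesssim\fa\nm g_{(n'+2d)}\sum_{|\alpha|\le n'+2}\nm{D^\alpha U}_{L^{p_1'}}\lesssim\fa A^2 .
\]

\medskip\noindent$\diamond$ \textbf{Conclusion.} The difference $g-g^\lin$ solves \eqref{eq:H} with $\bar g=0$, $S=\nu\cT(g,g)$ and zero datum. By \eqref{eq:Theta}, $\nu\int_0^{1/\nu}\fa\lesssim1/A_\nu$. Corollary \ref{cor:F}, applied to $g^\lin$ and to $g-g^\lin$, gives the two remaining bounds.\qed

\subsection{Proof of Theorem \ref{thm:main} for $t\le1/\nu$}
Use Proposition \ref{prop:nl} with a large index. Since $A^2/A_\nu\lesssim A$, it bounds $f$ by $A$ and $f-f^\lin$ by $A^2/A_\nu$ in $\cF^{2n+d}$. The derivatives $Y^\alpha$ give (i). For (ii), write $t\nabla_x=Z-\nabla_v$ and move the $v$-derivatives onto $\varphi$. This bounds $|tk|^n|\hat\rho|$, while (i) with a larger index bounds $\br k^n|\hat\rho|$. The same argument applied to $f-f^\lin$ gives (iii).

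\subsection{Proof of Theorem \ref{thm:main} for $t\ge1/\nu$}\label{sec:late}
Here $L_\nu=R_\nu$, so (ii) follows from (i) with a larger $n$. We may assume $n>d$. Set
\[
u(\tau,y,v)=f\big((1+\tau)/\nu,\,y/\nu,\,v\big),\qquad\hat u(\tau,\xi)=\nu^d\hat f\big((1+\tau)/\nu,\nu\xi\big).
\]
Then $u$ must solve \eqref{eq:f} with $\nu=1$. At $\tau=0$ we have $Y=\nabla_y$ and $Z=\nabla_v+\nabla_y$. So, for any prescribed $K'$, Proposition \ref{prop:nl} with a large index gives
\begin{equation}\label{eq:u0}
\sup_\xi\br\xi^{K'+d}\nm{\br v^{K'}\hat u(0,\xi)}_{H^{K'}}\lesssim\epsilon:=\nu^dA\lesssim\eps_0 .
\end{equation}
For $u-u^\lin$ the same bound holds with $\nu^dA^2/A_\nu$ in place of $\epsilon$. We use two results of Strain, valid for $d\ge3$ and all kernels \eqref{eq:ker}.

First, \cite[Theorem 1.1]{St} shows that for each $K$ there is $K'$ with the following property. If $\nm{\br v^{K'}u(0)}_{H^{K'}_{y,v}}$ is small and $\mu+\sqrt\mu u(0)\ge0$, then there is a unique global solution, $\mu+\sqrt\mu u\ge0$, and
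\begin{equation}\label{eq:St1}
\sup_\tau\nm{\br v^Ku(\tau)}_{H^K_{y,v}}\lesssim\nm{\br v^{K'}u(0)}_{H^{K'}_{y,v}} .
\end{equation}
This continues our solution to all times.

Second, let $\mathbf B=\cL+v\cdot\nabla_y$. By \cite[Theorem 2.1]{St} with $r=2$, there is $n_1\ge n$ such that
\[
\nm{\br v^n|\nabla_y|^je^{-\tau\mathbf B}\phi}\lesssim(1+\tau)^{-j/2}\nm{\br v^{n_1}\br{\nabla_y}^j\phi},\qquad j\in\{0,n\}.
\]
Localizing in frequency, as in Corollary \ref{cor:F}, we get
\[
\nm{\br v^ne^{-\tau(\cL+i\xi\cdot v)}\phi}_{L^2_v}\lesssim\br{\sqrt\tau\min\{1,|\xi|\}}^{-n}\nm{\br v^{n_1}\phi}_{L^2_v}.
\]
Put $\fm(\tau,\xi)=\br{\sqrt{1+\tau}\,\xi}^n$, which equals $\br{R_\nu k}^n$. For $\tau'\le\tau$,
\[
\fm(\tau,\xi)\lesssim\fm(\tau',\xi)\br{\sqrt{\tau-\tau'}\min\{1,|\xi|\}}^n .
\]
So Duhamel's formula bounds $X(\tau)=\sup_\xi\fm\nm{\br v^n\hat u}_{L^2_v}$ by
\begin{equation}\label{eq:Duh}
X(\tau)\lesssim\epsilon+\int_0^\tau\sup_\xi\fm(\tau',\xi)\nm{\br v^{n_1}\widehat{\Gamma(u,u)}(\tau',\xi)}_{L^2_v}\dd\tau' .
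\end{equation}

By Lemma \ref{lem:K}(c), there is $n_2$ such that
\[
\nm{\br v^{n_1}\Gamma(\phi_1,\phi_2)}_{L^2_v}\lesssim\nm{\br v^{n_2}\phi_1}_{H^{n_2}}\nm{\br v^{n_2}\phi_2}_{H^{n_2}}.
\]
Choose $\zeta\in(0,\frac12)$ so small that $n\zeta-d(1-\zeta)/2\le-5/4$. Choose $K\ge n_2/\zeta$, and let $V=\br\xi^n\nm{\br v^K\hat u}_{H^K}$. By \eqref{eq:u0} and \eqref{eq:St1}, used with $K+n$, we have $\nm V_{L^2_\xi}\lesssim\epsilon$. In particular $X$ is locally bounded, by \eqref{eq:Duh} and Cauchy--Schwarz. Interpolation gives
\[
\nm{\br v^{n_2}\hat u}_{H^{n_2}}\lesssim\nm{\hat u}_{L^2_v}^{1-\zeta}\nm{\br v^K\hat u}_{H^K}^\zeta\lesssim X^{1-\zeta}\fm^{-1}(1+\tau)^{n\zeta/2}V^\zeta .
\]
Insert this into the convolution defining $\widehat{\Gamma(u,u)}$, and use $\fm(\xi)\lesssim\fm(\xi')+\fm(\xi-\xi')$. By H\"older's inequality, the integrand in \eqref{eq:Duh} is at most
\[
CX^{2-2\zeta}(1+\tau')^{n\zeta}\nm{\fm^{-1}}_{L^{1/(1-\zeta)}_\xi}\nm V_{L^2_\xi}^{2\zeta}\lesssim\epsilon^{2\zeta}X^{2-2\zeta}(1+\tau')^{-5/4}.
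\]
For small $\epsilon$, a continuity argument on the right side of \eqref{eq:Duh} gives $X\lesssim\epsilon$, and the integral there is $O(\epsilon^2)$. Undoing the scaling proves (i). The difference $u-u^\lin$ is that Duhamel integral plus the linear evolution of its value at $\tau=0$. Since $\nu^{-d}\epsilon^2=\nu^dA^2\lesssim A^2/A_\nu$, we also obtain (iii).\qed

\section{Sharpness of the threshold}

We now prove Theorem \ref{thm:sharp}. Fix a nonzero $\phi\in C_c^\infty(\R^d)$ with $\phi\ge0$. It is not a Maxwellian, so $Q(\phi,\phi)\ne0$ by the $H$-theorem. We can therefore choose $\chi\in C_c^\infty(\R^d)$ such that
\[
I_0:=\int\phi^2\chi\dd v\int Q(\phi,\phi)\chi\dd v\ne0 .
\]
Define
\[
f^0_t=\mu^{-1/2}\phi(x-tv)\phi(v),\qquad\Psi_t=\sqrt\mu\,\chi(x-tv)\chi(v),\qquad I(t)=\br{\Gamma(f^0_t,f^0_t),\Psi_t},
\]
and take $f^0=f^0_0$. The function $I$ is continuous, and $I(0)=I_0$.

For $t>0$, substitute $y=x-tv$ and $y_*=x-tv_*$ in the weak form of $Q$, and replace $\sigma$ by $-\sigma$. Then $y'=x-tv'$ is the outgoing velocity in a collision of $y$ and $y_*$. (This rescaling also underlies the leaf identity of \cite{Li}.) We find
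\begin{multline*}
t^{d+\gamma}I(t)=\int B(y-y_*,\sigma)\,\phi(y_*)\phi(y)\,\phi\Big(v+\frac{y-y_*}t\Big)\phi(v)\\
\times\Big[\chi(y')\chi\Big(v+\frac{y-y'}t\Big)-\chi(y)\chi(v)\Big]\dd\sigma\dd y_*\dd y\dd v .
\end{multline*}
By Taylor's formula, the $\sigma$-integral is $O(|y-y_*|^\gamma)$ uniformly in $t\ge1$. It is supported in a fixed compact set. Dominated convergence gives
\begin{equation}\label{eq:Iinf}
t^{d+\gamma}I(t)\to I_0\qquad\text{as }t\to\infty .
\end{equation}

Let $t\le T\le t_\nu$. On this interval $R=R_1=1$, so both $\sw$ and the fields $D$ commute with transport. The coefficients $c_j$ do not depend on $A$ or $\nu$. Lemmas \ref{lem:K}, \ref{lem:mu} and \ref{lem:disp}, with $q=\frac14$, and Proposition \ref{prop:nl} give
\begin{gather*}
\nm{\cL\Psi_t}\lesssim\br t^{2s},\qquad\nm{\cL f}_{(2d)}\lesssim\br t^{2s}A,\qquad\nm{\Gamma(f,f)}_{(2d)}\lesssim\fa A^2,\\
|\br{\Gamma(f_1,f_2),\Psi_t}|\lesssim\fa\nm{f_1}_{(2d)}\nm{f_2}_{(2d)} .
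\end{gather*}
Integrating \eqref{eq:f} along characteristics, we obtain
\[
\nm{f(t)-Af^0_t}_{(2d)}\lesssim Ae_T,\qquad e_T:=\nu\br T^{1+2s}+A/A_\nu .
\]
Let $J(t)=\br{f-f^\lin,\Psi_t}$. Since $\cL$ is symmetric,
\[
J'=-\nu\br{f-f^\lin,\cL\Psi_t}+\nu\br{\Gamma(f,f),\Psi_t}.
\]
By Theorem \ref{thm:main}(iii), $\nm{f-f^\lin}\lesssim A^2/A_\nu$. Using this in the first term, and replacing $f$ by $Af_t^0$ in the second, we get
\begin{equation}\label{eq:J}
\Big|J(T)-\nu A^2\int_0^TI\dd t\Big|\lesssim e_T\,\frac{A^2}{A_\nu}.
\end{equation}

If $\gamma>1-d$, fix $T\le1$ so small that $\int_0^TI\ne0$. The main term in \eqref{eq:J} is then comparable to $A^2/A_\nu$. It dominates the error when $\nu$ and $A/A_\nu$ are small.

If $\gamma\le1-d$, take $T=\zeta t_\nu$ with $\zeta\in(0,1)$. For $\nu\le\nu_0(\zeta)$, \eqref{eq:Iinf} and \eqref{eq:Anu} give
\[
\nu\Big|\int_0^TI\dd t\Big|\gtrsim\frac{\zeta^{1-d-\gamma}}{A_\nu},\qquad e_T\lesssim\zeta^{1+2s}+\frac A{A_\nu},
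\]
with constants independent of $\zeta$. Since $1-d-\gamma<1+2s$, the main term dominates if we choose first $\zeta$ and then $A/A_\nu$ small.

In both cases $|J(T)|\gtrsim A^2/A_\nu$. The norm $\nm{\Psi_T}$ is a fixed constant, so the theorem follows.\qed

\appendix
\section{Local solutions}

Let $\omega=\sw$ and $M^\sharp=M+2M_1+d$. Let $E^\sharp$ be the energy with indices $(N+2,M^\sharp)$.

\begin{lemma}\label{lem:local}
Suppose that at a time $t_0<1/\nu$ we have $\mu_q+g\ge0$, $E^\sharp[g]<\infty$ and $\br v^Mg\in L^1$. Then \eqref{eq:B} has a nonnegative solution on $[t_0,\min\{t_0+\tau,1/\nu\}]$, where $\tau>0$ depends only on $\nu$ and on an upper bound for $E[g](t_0)$. On this interval $E^\sharp[g]$ and $\nm{\br v^Mg}_{L^1}$ are bounded, and the solution is unique in this class. The equation for $g^\lin$ has a solution with the same bounds on $[0,1/\nu]$.
\end{lemma}

\begin{proof}
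Constants may now depend on $\nu$. Replace $B$ by $\one_{\theta>\eps}\,\chi_\eps(|v-v_*|)B$, where $\chi_\eps(r)=\chi(\eps\log r)$ and $\chi\in C_c^\infty$ is a cutoff equal to $1$ near $0$. The truncated collision terms in \eqref{eq:H} are bounded on the space defined by $E^\sharp$, and $\dot q\le0$. Picard iteration gives a local solution, which continues as long as $E^\sharp$ stays bounded. As usual with cutoff, $F\ge0$ persists, because the gain term is positive and the loss term is a bounded multiplication.

We have $\chi_\eps(r/\cos\vartheta)=\chi_\eps(r)+O(\vartheta^2)$ uniformly in $\eps$. So the proof of Lemma \ref{lem:K} applies with uniform constants, once the negative term in (e) is discarded. We may therefore use at all times the estimates of Section \ref{sec:lin} that were given for $t\le t_\nu$, and bound $\dot R/R$ by a constant. When $\varrho>0$, we absorb $\br v^\varrho$ using $|\dot q|\ge\delta\nu$. This gives $\frac{\rm d}{{\rm d}t}E\le C(E)E$ with $C(E)$ increasing and independent of $\eps$, and this inequality determines $\tau$.

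The higher norms obey linear inequalities on the same interval. With indices $(N,M^\sharp)$, the coefficient $\bar g=g$ enters only through $\nm g_{(N)}$. With indices $(N+2,M^\sharp)$, one of the two factors of $\cT$ in each term carries fewer than $N$ derivatives, counting those spent in Lemma \ref{lem:disp}, because $N\ge4d+10$. That factor is controlled by the previous energy. Hence $E^\sharp$ is bounded uniformly in $\eps$.

With $\bar g$ frozen, the truncated equation is also well posed in weighted $L^1$. The differential inequality for the $L^1$ norm in Section \ref{sec:nl}, now with weight $\br v^M$, gives a uniform bound. Local compactness and Fatou's lemma let us pass to the limit $\eps\to0$. The linear equation is treated in the same way.

Finally, the difference $H$ of two solutions $g_1,g_2$ has the collision terms $\nu\cT(\mu_q+g_1,H)+\nu\cT(H,\mu_q+g_2)$. Lemma \ref{lem:K}(e), Lemma \ref{lem:mu}(c) and \eqref{eq:high} give $\frac{\rm d}{{\rm d}t}\nm H_{(0)}^2\lesssim\nm H^2_{(0)}$, so $H=0$.
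\end{proof}

The two extra derivatives and the extra moments in $E^\sharp$ justify the integrations by parts in Section \ref{sec:lin}. They also make $E[g]$ continuous in time.

\end{document}
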